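\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\newcommand\eps{\varepsilon}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Couplings and the Jacobson radical of a CSL algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the Jacobson radical of the algebra of an arbitrary commutative subspace lattice, confirming a conjecture of Hopenwasser from 1976. An operator $T$ in the algebra lies in the radical if and only if its block diagonal parts along finite sublattices can be made arbitrarily small in norm. More precisely, the infimum of these norms equals both the distance from $T$ to the radical and the largest spectral radius of $AT$, where $A$ runs over the unit ball of the algebra. The description extends to all weak* closed algebras that contain a masa. The proof is based on the duality between couplings and potentials.
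\end{abstract}

\maketitle

\section{Introduction}\label{s_intro}

Ringrose's Theorem \cite{ringrose} describes the Jacobson radical of a nest algebra in spatial terms: an operator in the algebra is radical precisely when its block diagonal part along a suitable finite subnest is as small in norm as we please. The same condition makes sense in the algebra of any commutative subspace lattice (CSL). These algebras were introduced by Arveson \cite{arveson} and form one of the main classes of non-selfadjoint operator algebras (see \cite{dav}). Hopenwasser \cite{hop76} showed that, for them, Ringrose's condition is still sufficient for membership in the radical, and conjectured that it is necessary. The question was pursued by Hopenwasser and Larson \cite{hl}. The strongest results known to us are due to Davidson and Orr \cite{do}, who proved the conjecture for lattices of width two and reduced it, for completely distributive lattices, to a combinatorial problem. To our knowledge, the general case has remained open.

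In a nest, intervals on which an operator is large can be linked by rank one operators. In a general CSL such intervals may be incomparable, and the algebra may have no non-zero compact operators. What survives is a transport principle. By results of Lance \cite{lance} and Hopenwasser \cite{hop80}, a contraction in the algebra carries one unit vector to another exactly when their spectral distributions satisfy the inequalities of Strassen's Theorem \cite{strassen}. Skalski, Todorov and Turowska \cite{stt} studied a quantitative form of such statements in the setting of C*-algebras. They measure how much of a coupling can be placed on a given operator, and show by a separation argument that this capacity equals the least cost of a potential dominating the operator. We use their formula in the finite abelian case, where it is classical, and we use their method of trading a missing state for a potential.

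Our purpose is to prove Hopenwasser's conjecture by these means. Let $\cl L$ be a CSL, let $\cl A=\Alg\cl L$, and write $\Delta_{\cl F}(T)$ for the block diagonal part of $T$ along a finite sublattice $\cl F$. We show in Theorem \ref{th_main} that
$$\inf_{\cl F}\|\Delta_{\cl F}(T)\|\ =\ \dist(T,\Rad\cl A)\ =\ \max\{r(AT): A\in\cl A,\ \|A\|\leq 1\},\qquad T\in\cl A,$$
where $r$ is the spectral radius. No assumption is made on the width or the distributivity of $\cl L$, or on the dimension of the space. With a supremum in place of the maximum, the formula holds in every weak* closed algebra containing a masa (Theorem \ref{th_masa}).

The proof has three steps. Suppose that $T$ is a contraction all of whose block diagonal parts have norm close to one. Duality first yields a mixed state whose distribution is almost unchanged by $T$; a similar alternative between states and scalings is familiar in robust control \cite{mt}. The state then has to be made pure. To this end we consider almost extremal products $A_KT\cdots A_1TA_0$, choosing the length $K$ in the way the central index is chosen in Wiman--Valiron theory \cite{hayman}. At distant times, such a product visits almost disjoint parts of the space, and these parts are joined by monotone couplings. Finally, we choose independent random signs in the different parts. Their fluctuations cancel along the couplings, leaving a single vector that is almost fixed by $AT$ for some contraction $A\in\cl A$.

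The paper is organised in the same order. Section \ref{s_dual} contains the definitions, the duality results and the construction of the mixed state. In Section \ref{s_pure} we pass from mixed states to vectors, arriving at Theorem \ref{th_fixed}. Section \ref{s_rad} identifies the radical, first for CSL algebras and then for algebras that need not be reflexive.

\smallskip

It remains to fix some notation. Hilbert spaces are complex, inner products are linear in the first variable, and $\xi\eta^*$ is the operator $\zeta\mapsto\ip{\zeta}{\eta}\xi$. Projections are orthogonal, $L^\perp=I-L$, and a masa is a maximal abelian selfadjoint algebra. For a set $\cl L$ of projections, $\Alg\cl L$ consists of the operators $A$ with $L^\perp AL=0$ for all $L\in\cl L$. For a set $\cl B$ of operators, $\Lat\cl B$ is the lattice of its invariant projections. The closed unit ball and the Jacobson radical of a Banach algebra $\cl B$ are denoted by $\Ball(\cl B)$ and $\Rad\cl B$.

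\section{Couplings over a commutative lattice and their basic properties}\label{s_dual}

This section introduces the parameters used in the sequel and relates them by duality.

\subsection{Definitions}\label{ss_def}

A \emph{CSL} on a Hilbert space $H$ is a strongly closed lattice of mutually commuting projections that contains $0$ and $I$. We fix a CSL $\cl L$ and put $\cl A=\Alg\cl L$. This algebra is weak* closed and contains the commutant $\cl L'$. An \emph{interval} is a projection of the form $E=LM^\perp$ with $L,M\in\cl L$. A product of intervals is an interval, and the map $A\mapsto EAE$ is multiplicative on $\cl A$ for every interval $E$.

Let $\mathfrak F$ be the set of finite sublattices of $\cl L$ containing $0$ and $I$, directed by inclusion. The \emph{atoms} of $\cl F\in\mathfrak F$ are the minimal projections $E_p$, $p\in\Omega_{\cl F}$, of the algebra generated by $\cl F$. They are intervals. Write $q\leq p$ if every $L\in\cl F$ that dominates $E_p$ also dominates $E_q$. This is a partial order on $\Omega_{\cl F}$, and the projections $L^\perp$, $L\in\cl F$, are exactly the sums of atoms over increasing subsets of $\Omega_{\cl F}$. Moreover,
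$$\Alg\cl F=\{A: E_qAE_p=0\mbox{ unless }q\leq p\}.$$
We set
$$\Delta_{\cl F}(T)=\sum_{p\in\Omega_{\cl F}}E_pTE_p .$$
Thus $\Delta_{\cl F}(T)$ is the average of $UTU$ over the unitaries $U=\sum_p\pm E_p$. If $\cl F\subseteq\cl G$, then $\Delta_{\cl G}\circ\Delta_{\cl F}=\Delta_{\cl G}$.

\begin{definition}
For $T\in\cl A$ and $k\geq0$, let
$$d(T)=\inf\{\|\Delta_{\cl F}(T)\|:\cl F\in\mathfrak F\}$$
and
$$m_k(T)=\sup\{\|A_kTA_{k-1}T\cdots A_1TA_0\|: A_0,\dots,A_k\in\Ball(\cl A)\}.$$
\end{definition}

Ringrose's condition is the equality $d(T)=0$. We will use two constructions of new lattices. If $E=L-M$ is a non-zero interval, with $M\leq L$, then the restrictions of the elements of $\cl L$ to $EH$ form a CSL $\cl L_E$, which is a copy of $\{N\in\cl L:M\leq N\leq L\}$. Its algebra is $E\cl AE$, and $d(ETE)$ has the same value for $\cl L$ and for $\cl L_E$. Also, $\cl L\otimes I$ is a CSL on $H\otimes\bb C^m$, and $d(T\otimes I)=d(T)$.

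The next lemma contains the known direction of the conjecture.

\begin{lemma}\label{l_easy}
\begin{itemize}
\item[(i)] Let $\cl B$ be a norm closed algebra with $\cl L\subseteq\cl B\subseteq\cl A$. If $T\in\cl B$ and $A\in\Ball(\cl B)$, then $r(AT)\leq\dist(T,\Rad\cl B)\leq d(T)$.
\item[(ii)] If $T\in\cl A$, then $\limsup_k m_k(T)^{1/k}\leq d(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cl F\in\mathfrak F$ have $N$ atoms. The map $\Delta_{\cl F}$ is a contractive homomorphism on $\Alg\cl F$, and any product of $N$ elements of its kernel is zero.

(i) The operator $T-\Delta_{\cl F}(T)$ lies in a nilpotent ideal of $\cl B$, hence in $\Rad\cl B$. This gives the second inequality. The first holds because $r(AT)=r(AT-AR)$ for every $R\in\Rad\cl B$.

(ii) Let $\rho>\|\Delta_{\cl F}(T)\|$. For $A\in\Ball(\cl A)$, the operator $AT$ is the sum of $\Delta_{\cl F}(AT)$, of norm at most $\rho$, and an element of the kernel, of norm at most $2\|T\|$. Expanding the product gives
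$$m_k(T)\leq\sum_{i<N}\binom ki(2\|T\|)^i\rho^{k-i},$$
and the claim follows.
\end{proof}

\subsection{A Kantorovich type duality}\label{ss_kant}

Let $\mu$ and $\nu$ be probability measures on a finite set $\Omega$, and let $c:\Omega\times\Omega\to[0,1]$. For the algebra of functions on $\Omega$, the duality formula of \cite[Theorem 2.6]{stt} reads
\begin{equation}\label{eq_stt}
\max_\sigma\sigma(c)=\inf\{\mu(a)+\nu(a'): a,a'\geq0,\ c(p,q)\leq a(p)+a'(q)\mbox{ for all }p,q\}.
\end{equation}
Here $\sigma$ runs over the \emph{couplings} of $\mu$ and $\nu$, that is, the measures on $\Omega\times\Omega$ with these marginals.

The \emph{distribution} of a unit vector $x\in H$ on $\Omega_{\cl F}$ is the measure $p\mapsto\|E_px\|^2$. For unit vectors $x,y$ and $\eps\geq0$, we write $x\succeq_\eps y$ if
$$\|L^\perp y\|^2\leq\|L^\perp x\|^2+\eps,\qquad L\in\cl L.$$
The following is an approximate form of the theorems of Strassen \cite{strassen} and Hopenwasser \cite{hop80}.

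\begin{lemma}\label{l_move}
Let $x$ and $y$ be unit vectors with $x\succeq_\eps y$.
\begin{itemize}
\item[(i)] For each $\cl F\in\mathfrak F$, the distributions $\mu$ of $x$ and $\nu$ of $y$ have a coupling $\sigma$ with $\sigma\{(p,q):q\leq p\}\geq1-\eps$.
\item[(ii)] There exists $A\in\Ball(\cl A)$ with $\|Ax-y\|\leq\sqrt{2\eps}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $a,a'\geq0$ and that $a(p)+a'(q)\geq1$ whenever $q\leq p$. The function $h(p)=\max_{q\leq p}\max\{1-a'(q),0\}$ is increasing, takes values in $[0,1]$, and satisfies $a\geq h$ and $a'\geq1-h$. Hence
$$\mu(a)+\nu(a')\geq1-\int_0^1\big(\nu\{h>s\}-\mu\{h>s\}\big)\,ds\geq1-\eps .$$
Now apply (\ref{eq_stt}) to the characteristic function of $\{(p,q):q\leq p\}$.

(ii) With $\sigma$ as in (i), and omitting the terms with $\sigma(p,q)=0$, put
\begin{equation}\label{eq_Asigma}
A_\sigma=\sum_{q\leq p}\frac{\sigma(p,q)}{\mu(p)\nu(q)}\,(E_qy)(E_px)^*\in\Alg\cl F .
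\end{equation}
By the Cauchy--Schwarz inequality,
$$|\ip{A_\sigma\xi}{\eta}|\leq\sum_{p,q}\sigma(p,q)\frac{\|E_p\xi\|}{\mu(p)^{1/2}}\frac{\|E_q\eta\|}{\nu(q)^{1/2}}\leq\|\xi\|\|\eta\|.$$
Also $\ip{A_\sigma x}{y}=\sigma\{q\leq p\}\geq1-\eps$. A weak* cluster point $A$ of these operators along $\mathfrak F$ lies in $\Ball(\cl A)$ and satisfies $\ip{Ax}{y}\geq1-\eps$. Thus $\|Ax-y\|^2\leq2\eps$.
\end{proof}

A \emph{potential} is an operator $b=\sum_pb_pE_p$, where the $E_p$ are the atoms of some $\cl F\in\mathfrak F$ and $p\mapsto b_p$ is increasing and strictly positive. Let $\varrho$ be the Cauchy probability measure with $\int e^{its}d\varrho(t)=e^{-|s|/2}$. Comparing the blocks $E_q(\cdot)E_p$ with $q\leq p$, we see that
\begin{equation}\label{eq_poisson}
b^{1/2}Ab^{-1/2}=\int_{\bb R}b^{it}Ab^{-it}\,d\varrho(t),\qquad A\in\cl A.
\end{equation}
In particular, $\|b^{1/2}Ab^{-1/2}\|\leq\|A\|$.

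\begin{definition}
For $x,y\in H$, let
$$\alpha(x,y)=\sup\{|\ip{Ax}{y}|:A\in\Ball(\cl A)\},$$
$$\beta(x,y)=\inf\{\|b^{1/2}x\|\,\|b^{-1/2}y\|: b\mbox{ is a potential}\},$$
and
$$\aff(x,y)=\inf_{\cl F\in\mathfrak F}\ \sum_{p\in\Omega_{\cl F}}\|E_px\|\,\|E_py\| .$$
\end{definition}

The last sum decreases as $\cl F$ grows, so $\aff(x,y)$ is a limit along $\mathfrak F$. It is the Hellinger affinity of the spectral distributions of $x$ and $y$.

\begin{theorem}\label{th_dual}
For all $x,y\in H$, we have $\aff(x,y)\leq\alpha(x,y)=\beta(x,y)$.
\end{theorem}

\begin{proof}
The inequality $\alpha\leq\beta$ follows from (\ref{eq_poisson}), and $\aff\leq\beta$ follows from the Cauchy--Schwarz inequality. To show that $\beta\leq\alpha$, it suffices, by weak* compactness, to find for each $\cl F\in\mathfrak F$ a contraction $A\in\Alg\cl F$ with $\re\ip{Ax}{y}\geq\beta(x,y)$.

Put $\mu(p)=\|E_px\|^2$ and $\nu(p)=\|E_py\|^2$, and assume first that all these numbers are positive. Let $b$ minimise
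$$\sum_p\big(\mu(p)b_p+\nu(p)b_p^{-1}\big)$$
over the increasing functions $\Omega_{\cl F}\to(0,\infty)$. If $U$ is an increasing set, then $b(1+t\chi_U)$ is increasing for $t\geq0$. Differentiating at $t=0$ gives
\begin{equation}\label{eq_first}
\sum_{p\in U}\nu(p)b_p^{-1}\leq\sum_{p\in U}\mu(p)b_p .
\end{equation}
If $U=\{p:b_p\geq u\}$ for some $u$, then small negative $t$ are allowed too, and equality holds in (\ref{eq_first}). In particular, $\|b^{1/2}x\|^2$ and $\|b^{-1/2}y\|^2$ have a common value $s$, and $s\geq\beta(x,y)$.

Let $x'=s^{-1/2}b^{1/2}x$ and $y'=s^{-1/2}b^{-1/2}y$. By (\ref{eq_first}) and Lemma \ref{l_move} (i), applied to the lattice $\cl F$, the distributions of $x'$ and $y'$ have a coupling $\sigma$ supported on $\{q\leq p\}$. The cases of equality in (\ref{eq_first}) show that $b_p=b_q$ on the support of $\sigma$. Hence the contraction $A_\sigma$, defined by (\ref{eq_Asigma}) for $x'$ and $y'$, commutes with $b$. Therefore $\ip{A_\sigma x}{y}=s\ip{A_\sigma x'}{y'}=s$, as required.

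In general, add to $x$ and to $y$ small non-zero vectors in the atoms on which they vanish. This does not decrease the products $\|b^{1/2}x\|\|b^{-1/2}y\|$ for the potentials $b$ built on $\cl F$. Apply the above to the new vectors, let the perturbations tend to zero, and take a weak* cluster point.
\end{proof}

We will apply the theorem to vectors that may have very large norm compared with $\alpha(x,y)$. It allows us to replace them by unit vectors.

\begin{corollary}\label{c_step}
Let $0<\tau\leq1/10$, and let $S\in\cl A$ with $\|S\|\leq1+\tau$. Suppose that $\ip{Sx}{y}=1$ and $\alpha(x,y)<1+\tau$. Then there are unit vectors $v,w$ such that $\|Sv-w\|\leq3\sqrt\tau$ and, for every contraction $f\in C^*(\cl L)$,
$$|\ip{Sfx}{y}-\ip{fv}{v}|\leq3\sqrt\tau,\qquad|\ip{fSx}{y}-\ip{fw}{w}|\leq3\sqrt\tau .$$
\end{corollary}

\begin{proof}
Choose a potential $b$ with $\lambda:=\|b^{1/2}x\|\|b^{-1/2}y\|<1+\tau$. Let $v_0$ and $w_0$ be the normalisations of $b^{1/2}x$ and $b^{-1/2}y$, and put $S_0=\lambda b^{1/2}Sb^{-1/2}$. Then $\|S_0\|\leq(1+\tau)^2$, and
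$$\ip{Sfx}{y}=\ip{fv_0}{S_0^*w_0},\qquad\ip{fSx}{y}=\ip{fS_0v_0}{w_0}.$$
In particular $\ip{S_0v_0}{w_0}=1$, so $\|S_0v_0-w_0\|^2$ and $\|S_0^*w_0-v_0\|^2$ are at most $(1+\tau)^4-1\leq5\tau$. The two displayed estimates of the statement therefore hold for $v_0$ and $w_0$. They hold also for $v=b^{-it}v_0$ and $w=b^{-it}w_0$, for any real $t$. By (\ref{eq_poisson}), we can choose $t$ so that $\re\ip{Sv}{w}\geq\lambda^{-1}\geq1-\tau$. Then
$$\|Sv-w\|^2\leq(1+\tau)^2+1-2(1-\tau)\leq5\tau .\qedhere$$
\end{proof}

\subsection{Almost invariant mixed states}\label{ss_mixed}

Let $\cl H_0$ be the convex hull of $\{L^\perp:L\in\cl L\}$, and let $\cl H$ be its weak operator closure. Then $\cl H$ is also the strong closure of $\cl H_0$, and it is weak* compact. The following fact goes back to \cite{arveson}.

\begin{lemma}\label{l_spec}
If $h\in\cl H$ and $s\geq0$, then $\chi_{[0,s]}(h)\in\cl L$.
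\end{lemma}

\begin{proof}
The elements of $\cl H_0$ are the operators $\sum_ph_pE_p$, where $\cl F\in\mathfrak F$ and $p\mapsto h_p$ is an increasing function from $\Omega_{\cl F}$ to $[0,1]$. Hence $\cl H_0$ is preserved by every continuous non-decreasing function $[0,1]\to[0,1]$. Since the continuous functional calculus is strongly continuous on bounded sets, the same holds for $\cl H$. Taking an increasing limit, we get $Q:=I-\chi_{[0,s]}(h)\in\cl H$. Let $h_i\in\cl H_0$ tend to $Q$ strongly, and put $Q_i=\chi_{(1/2,1]}(h_i)$. Then $Q_i^\perp\in\cl L$, and $(Q_i-Q)^2\leq4(h_i-Q)^2$ by commutativity. Thus $Q_i\to Q$ strongly, and $Q^\perp\in\cl L$.
\end{proof}

\begin{proposition}\label{p_mixed}
Let $0<\kappa<1/2$, and let $T\in\Ball(\cl A)$ satisfy $d(T)^2>1-\kappa$. Then there exist $m\in\bb N$, a unit vector $V\in H\otimes\bb C^m$ and a contraction $B\in\Alg(\cl L\otimes I)$ such that
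$$\|B(T\otimes I)V-V\|\leq4\sqrt\kappa .$$
\end{proposition}

\begin{proof}
We claim that there is a density operator $\rho$ of finite rank with
\begin{equation}\label{eq_state}
\Tr\big(\rho(h-T^*hT)\big)\leq2\kappa,\qquad h\in\cl H .
\end{equation}
Suppose not. The left hand side is affine in $\rho$, and affine and weak* continuous in $h$. By the minimax theorem \cite{fan}, there is then a single $h\in\cl H$ with $h-T^*hT\geq2\kappa I$. By Lemma \ref{l_spec}, the projections $\chi_{[0,j\kappa]}(h)$, $j\in\bb N$, together with $0$, form some $\cl F\in\mathfrak F$. For each atom $E$ of $\cl F$ there is $c\in[0,1]$ with $cE\leq hE\leq(c+\kappa)E$. If $v\in EH$ is a unit vector, then
$$2\kappa\leq\ip{hv}{v}-\ip{hTv}{Tv}\leq c+\kappa-c\|ETv\|^2\leq\kappa+1-\|ETv\|^2 .$$
Hence $\|\Delta_{\cl F}(T)\|^2\leq1-\kappa$, a contradiction.

Write $\rho=\sum_{k=1}^mv_kv_k^*$, and put $V=\sum_kv_k\otimes e_k$ and $W=(T\otimes I)V$. By (\ref{eq_state}),
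$$\|(L^\perp\otimes I)V\|^2\leq\|(L^\perp\otimes I)W\|^2+2\kappa,\qquad L\in\cl L .$$
In particular, $1-2\kappa\leq\|W\|\leq1$, and $W/\|W\|\succeq_{2\kappa}V$ for the lattice $\cl L\otimes I$. Lemma \ref{l_move} (ii) gives a contraction $B\in\Alg(\cl L\otimes I)$ with $\|BW-V\|\leq2\sqrt\kappa+2\kappa\leq4\sqrt\kappa$.
\end{proof}

\section{From mixed states to vectors}\label{s_pure}

We now show that the multiplicity $m$ in Proposition \ref{p_mixed} can be removed. Since there is no bound on $m$, all estimates have to be independent of it.

\subsection{Extremal products}\label{ss_relay}

We first look for many almost isometric steps that occupy almost disjoint regions and follow one another in the order $\succeq$.

\begin{definition}\label{d_relay}
Let $S\in\cl A$, $n\in\bb N$ and $\delta>0$. An \emph{$(n,\delta)$-relay} for $S$ is a list of unit vectors $v_1,w_1,v_2,w_2,\dots,v_n,w_n$ such that
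\begin{itemize}
\item[(a)] $\|Sv_i-w_i\|\le\delta$ for every $i$;
\item[(b)] $u\succeq_\delta u'$ whenever $u$ precedes $u'$ in the list;
\item[(c)] $\aff(v_i,v_j)\leq\delta$ and $\aff(w_i,w_j)\leq\delta$ whenever $i\neq j$.
\end{itemize}
\end{definition}

\begin{proposition}\label{p_relay}
Given $n\in\bb N$ and $\delta\in(0,1)$, there is $\tau\in(0,\delta)$ with the following property. For every $\theta\in(0,\tau]$ there is $K_0\in\bb N$ such that, for any CSL $\cl L$, every $S\in\Alg\cl L$ with
$$\|S\|\leq1+\tau,\qquad d(S)<e^{-\theta}\qquad\mbox{and}\qquad m_{K_0}(S)\geq1/2$$
has an $(n,\delta)$-relay.
\end{proposition}

\begin{proof}
Put $\gamma=\delta^2/36$ and $\tau=\gamma^2/27$. Choose $C>0$ with
$$\Big(1-\frac1{4n^2}\Big)^{C/2}\leq\frac\delta4 .$$
Given $\theta$, choose $K_0$ with $e^{\theta K_0}(K_0+1)^{-C}>2e^{2n}$. Let $S$ be as in the statement, and write $m_k=m_k(S)$.

\smallskip

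\emph{The length.} By Lemma \ref{l_easy} (ii), the sequence
$$m_k\,e^{\theta k}(k+1)^{-C},\qquad k\geq0,$$
tends to zero, so it attains its maximum at some index $K$. Its terms with $k<n$ are at most $e^{2n}$, while its term at $K_0$ exceeds $e^{2n}$. Hence $K\geq n$ and $m_K>0$. Maximality gives
\begin{equation}\label{eq_conc}
m_{K-1}\leq e^\theta m_K\quad\mbox{and}\quad m_{K+j}\,m_{K-j}\leq m_K^2\Big(1-\frac{j^2}{(K+1)^2}\Big)^C,\quad0\leq j\leq K .
\end{equation}
Let $J=\lfloor K/n\rfloor$, and note that $J\geq(K+1)/(2n)$.

Choose $A_0,\dots,A_K\in\Ball(\cl A)$ and unit vectors $x,y$ with
$$c:=\ip{A_KSA_{K-1}S\cdots A_1SA_0x}{y}>\frac{m_K}{1+\tau}.$$
For $1\leq k\leq K$, set
$$x_k=A_{k-1}S\cdots A_1SA_0x,\qquad y_k=c^{-1}(A_KS\cdots A_{k+1}SA_k)^*y .$$
These products contain $k-1$ and $K-k$ factors $S$, respectively, and $\ip{Sx_k}{y_k}=1$. Joining an initial part of the product to a final part by an arbitrary contraction of $\cl A$, we obtain
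\begin{equation}\label{eq_splice}
\alpha(x_k,y_k)\leq\frac{m_{K-1}}c,\qquad\alpha(x_k,S^*y_l)=\sup_{A\in\Ball(\cl A)}|\ip{SAx_k}{y_l}|\leq\frac{m_{K+k-l}}c,
\end{equation}
and likewise $\alpha(Sx_k,y_l)\leq m_{K+k-l}/c$, for all $k$ and $l$.

Define functionals on $C^*(\cl L)$ by
$$\pi_k^-(f)=\ip{Sfx_k}{y_k},\qquad\pi_k^+(f)=\ip{fSx_k}{y_k}.$$
By (\ref{eq_conc}) and (\ref{eq_splice}), $\alpha(x_k,y_k)\leq e^\tau(1+\tau)<1+3\tau$. Apply Corollary \ref{c_step}, with $3\tau$ in place of $\tau$, to $x_{iJ}$ and $y_{iJ}$ for $i=1,\dots,n$. Since $3\sqrt{3\tau}=\gamma$, we obtain unit vectors $v_i,w_i$ with $\|Sv_i-w_i\|\leq\gamma$ and
\begin{equation}\label{eq_close}
|\pi_{iJ}^-(f)-\ip{fv_i}{v_i}|\leq\gamma\|f\|,\qquad|\pi_{iJ}^+(f)-\ip{fw_i}{w_i}|\leq\gamma\|f\| .
\end{equation}
In particular, (a) holds.

\smallskip

\emph{Proof of (b).} Let $\pi$ precede $\pi'$ in the list $\pi_1^-,\pi_1^+,\dots,\pi_K^-,\pi_K^+$. The product $A_KS\cdots SA_0$ splits as $B_3B_2B_1$ in such a way that
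$$\pi(f)=c^{-1}\ip{B_3B_2fB_1x}{y},\qquad\pi'(f)=c^{-1}\ip{B_3fB_2B_1x}{y}.$$
Let $L\in\cl L$ and $U=L-L^\perp$. Since $B_2\in\cl A$,
$$B_2L^\perp-L^\perp B_2=LB_2L^\perp=\tfrac12(B_2-UB_2U).$$
Each factor $U$ in $B_3UB_2UB_1$ can be absorbed into an adjacent $A_k$, so this operator has norm at most $m_K$. Hence
$$\re\pi(L^\perp)-\re\pi'(L^\perp)\geq\frac{c-m_K}{2c}\geq-\frac\tau2 .$$
Together with (\ref{eq_close}), this gives (b), because $\tau/2+2\gamma\leq\delta$.

\smallskip

\emph{Proof of (c).} Let $i\neq j$, $k=iJ$ and $l=jJ$. In the sums below, $E$ runs over the atoms of some $\cl F\in\mathfrak F$. By (\ref{eq_close}),
$$\sum_E\big|\pi_k^-(E)-\|Ev_i\|^2\big|\leq\gamma,$$
and the same holds for $\pi_l^-$ and $v_j$. Also, $\sum_E|\pi_k^-(E)|\leq1+\gamma$. Using the subadditivity of the square root and the Cauchy--Schwarz inequality to replace one factor at a time, we get
$$\sum_E\|Ev_i\|\|Ev_j\|\leq\sum_E|\pi_k^-(E)|^{1/2}|\pi_l^-(E)|^{1/2}+3\sqrt\gamma .$$
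Now $|\pi_k^-(E)|\leq\|Ex_k\|\|ES^*y_k\|$, and similarly for $l$. Regrouping the four factors, we see that the last sum is at most
$$\Big(\sum_E\|Ex_k\|\|ES^*y_l\|\Big)^{1/2}\Big(\sum_E\|Ex_l\|\|ES^*y_k\|\Big)^{1/2}.$$
Take the limit along $\mathfrak F$, and use Theorem \ref{th_dual}, (\ref{eq_splice}) and (\ref{eq_conc}). As $|k-l|\geq J$, the result is
$$\aff(v_i,v_j)\leq\frac{(m_{K+k-l}\,m_{K+l-k})^{1/2}}c+3\sqrt\gamma\leq(1+\tau)\frac\delta4+\frac\delta2\leq\delta .$$
The estimate for $w_i$ and $w_j$ is obtained in the same way from $|\pi_k^+(E)|\leq\|ESx_k\|\|Ey_k\|$.
\end{proof}

\subsection{Random signs}\label{ss_signs}

A relay with multiplicity can be turned into a single vector without multiplicity.

\begin{proposition}\label{p_signs}
There is an absolute constant $C_0$ with the following property. Let $T\in\Ball(\cl A)$, and suppose that, for some $m$, the operator $T\otimes I$ on $H\otimes\bb C^m$ has an $(n,n^{-2})$-relay with respect to $\cl L\otimes I$. Then there are $A\in\Ball(\cl A)$ and a unit vector $v\in H$ such that $\|ATv-v\|\leq C_0n^{-1/4}$.
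\end{proposition}

\begin{proof}
We may assume that $n$ exceeds any given absolute constant. Put $\delta=n^{-2}$, and denote the ampliations of elements of $C^*(\cl L)$ by the same letters. Write the vectors of the relay as $v_i=\sum_kv_{i,k}\otimes e_k$ and $w_i=\sum_kw_{i,k}\otimes e_k$. Let $g=(g_{i,k})$ be a family of independent uniform signs, and define vectors in $H$ by
$$v_i^g=\sum_kg_{i,k}v_{i,k},\qquad w_i^g=\sum_kg_{i,k}w_{i,k},\qquad v^g=\sum_iv_i^g,\qquad w^g=\sum_iw_i^g .$$
For every projection $E\in C^*(\cl L)$, expanding the powers gives
\begin{equation}\label{eq_moments}
\bb E\|Ev_i^g\|^2=\|Ev_i\|^2,\qquad\bb E\|Ev_i^g\|^4\leq3\|Ev_i\|^4 .
\end{equation}
We claim that
\begin{equation}\label{eq_Phi}
\Phi(g):=\sup_{L\in\cl L}\Big|\|L^\perp v^g\|^2-\sum_i\|L^\perp v_i\|^2\Big|\qquad\mbox{satisfies}\qquad\bb E\,\Phi\leq6\sqrt n .
\end{equation}
Since $g$ takes finitely many values, it is enough to estimate the supremum over $L\in\cl F$ and then take the limit along $\mathfrak F$.

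Fix $\cl F$. For $i\neq j$ and $L\in\cl F$, we have $|\ip{L^\perp v_i^g}{v_j^g}|\leq\sum_p\|E_pv_i^g\|\|E_pv_j^g\|$. The expectation of the right hand side is at most $\sum_p\|E_pv_i\|\|E_pv_j\|$. By condition (c), the cross terms in $\|L^\perp v^g\|^2$ thus contribute at most $n^2\delta=1$ in the limit.

We turn to the diagonal terms. By condition (b) and Lemma \ref{l_move} (i), the distributions of $v_i$ and $v_{i+1}$ on $\Omega_{\cl F}$ have a coupling that gives mass at least $1-\delta$ to $\{q\leq p\}$. Gluing these couplings, we obtain a Markov chain $(p_1,\dots,p_n)$, independent of $g$, in which $p_i$ has the distribution of $v_i$. With probability at least $1-n\delta$, it satisfies $p_1\geq p_2\geq\dots\geq p_n$. Put
$$Z_i=\frac{\|E_{p_i}v_i^g\|^2}{\|E_{p_i}v_i\|^2}-1 .$$
If $L^\perp$ corresponds to the increasing set $U$, then
$$\sum_i\big(\|L^\perp v_i^g\|^2-\|L^\perp v_i\|^2\big)=\bb E_{(p_1,\dots,p_n)}\sum_iZ_i\,\chi_U(p_i).$$
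For a fixed path $(p_1,\dots,p_n)$, the variables $Z_i$ are independent. By (\ref{eq_moments}), they have mean zero and variance at most $2$.

If the path is decreasing, then $\{i:p_i\in U\}$ is an initial segment for every $U$. The inner sum is then bounded in modulus by $\max_k|Z_1+\dots+Z_k|$. This bound does not depend on $U$ and, by Doob's inequality, has expectation at most $2\sqrt{2n}$. On the remaining paths we use the bound $\sum_i|Z_i|$, whose expectation is at most $2n$. The diagonal terms therefore contribute at most $2\sqrt{2n}+2n^2\delta$, and (\ref{eq_Phi}) follows.

The function $\Psi$, defined like $\Phi$ with $w$ in place of $v$, satisfies the same estimate. By condition (a), $\bb E\|Tv^g-w^g\|^2\leq n\delta^2$. We can thus fix $g$ with
$$\Phi(g)+\Psi(g)+\sqrt n\,\|Tv^g-w^g\|\leq13\sqrt n .$$
Then $\|v^g\|^2$ and $\|w^g\|^2$ differ from $n$ by at most $13\sqrt n$. Since $w_i\succeq_\delta v_{i+1}$, for every $L\in\cl L$ we have
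$$\|L^\perp v^g\|^2-\|L^\perp w^g\|^2\leq13\sqrt n+1+\sum_{i<n}\big(\|L^\perp v_{i+1}\|^2-\|L^\perp w_i\|^2\big)\leq15\sqrt n .$$
Hence the normalisations $v$ of $v^g$ and $w$ of $w^g$ satisfy $\|Tv-w\|\leq\eps$ and $w\succeq_\eps v$, where $\eps$ is an absolute constant times $n^{-1/2}$. Lemma \ref{l_move} (ii) gives $A\in\Ball(\cl A)$ with $\|ATv-v\|\leq\eps+\sqrt{2\eps}$.
\end{proof}

\subsection{Almost fixed vectors}\label{ss_fixed}

The hypothesis $d(S)<e^{-\theta}$ of Proposition \ref{p_relay} need not hold for the operator we start with. We will arrange it by a small perturbation that hardly acts on the vector $V$ of Proposition \ref{p_mixed}.

\begin{theorem}\label{th_fixed}
For every $\eta>0$ there is $\kappa>0$ with the following property. If $\cl L$ is a CSL on $H$ and $T\in\Alg\cl L$ is a contraction with $d(T)^2>1-\kappa$, then there are a contraction $A\in\Alg\cl L$ and a unit vector $v\in H$ such that $\|ATv-v\|<\eta$.
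\end{theorem}

\begin{proof}
Assume that $\eta<1$. Choose $n$ with $C_0n^{-1/4}<\eta$, and put $\delta=n^{-2}/2$. Let $\tau$ be given by Proposition \ref{p_relay}, put $\zeta=\eta^2/8$ and $\theta=\tau\zeta/2$, and let $K_0$ correspond to $\theta$. Finally, choose $\kappa>0$ with $5\sqrt\kappa\cdot2^{K_0}\leq1/2$. Let $T$ be as in the statement, and suppose that
\begin{equation}\label{eq_none}
\|ATv-v\|\geq\eta\quad\mbox{ for all }A\in\Ball(\cl A)\mbox{ and all unit vectors }v .
\end{equation}

Let $D$ be a weak* cluster point of the net $(\Delta_{\cl F}(T))_{\cl F\in\mathfrak F}$. It is a contraction in $\cl L'$. We claim that $\|D\|\leq1-\zeta$. Otherwise, there are unit vectors $v,w$ with $\re\ip{Dv}{w}>1-\zeta$, and there is $\cl F$ with $\re\ip{\Delta_{\cl F}(T)v}{w}>1-\zeta$. Hence $\re\ip{TUv}{Uw}>1-\zeta$ for some unitary $U=\sum_p\pm E_p$. Since $D^*$ commutes with $U$,
$$\|D^*TUv-Uv\|\leq\|TUv-Uw\|+\|D^*w-v\|<2\sqrt{2\zeta}=\eta .$$
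As $D^*\in\Ball(\cl A)$, this contradicts (\ref{eq_none}).

Let $V$ and $B$ be given by Proposition \ref{p_mixed}. A convex set of operators has the same weak and strong closures. Hence there is a finite convex combination $T_1=\sum_j\lambda_j\Delta_{\cl F_j}(T)$ with $\|((T_1-D)\otimes I)V\|\leq\sqrt\kappa$. Put
$$S=T-\frac\tau2(T_1-D)\in\cl A .$$
Then $\|S-T\|\leq\tau$, and so $\|S\|\leq1+\tau$. If $\cl F\in\mathfrak F$ contains every $\cl F_j$, then
$$\Delta_{\cl F}(S)=\Big(1-\frac\tau2\Big)\Delta_{\cl F}(T)+\frac\tau2D .$$
Thus $d(S)\leq1-\theta<e^{-\theta}$. On the other hand, $\|B(S\otimes I)V-V\|\leq5\sqrt\kappa$. Since $\|S\|\leq2$, it follows that
$$\|(B(S\otimes I))^{K_0}V-V\|\leq5\sqrt\kappa\cdot2^{K_0}\leq1/2 .$$
Therefore $m_{K_0}(S\otimes I)\geq1/2$ for the lattice $\cl L\otimes I$.

By Proposition \ref{p_relay}, $S\otimes I$ has an $(n,\delta)$-relay. As $\|S-T\|\leq\delta$, it is an $(n,n^{-2})$-relay for $T\otimes I$. Proposition \ref{p_signs} now contradicts (\ref{eq_none}).
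\end{proof}

\section{The radical}\label{s_rad}

We complete the proof by assembling almost fixed vectors of increasing accuracy, using a single element of the algebra.

\subsection{The reflexive case}\label{ss_refl}

Let $\varphi$ be a character of $C^*(\cl L)$. As in \cite{hop76,hl}, an interval $E$ with $\varphi(E)=1$ is called a \emph{test interval} for $\varphi$. The test intervals form a downward directed set $\cl E_\varphi$, and we put
$$N_\varphi(T)=\inf\{\|ETE\|:E\in\cl E_\varphi\}.$$
We recall the standard localisation argument.

\begin{lemma}\label{l_local}
\begin{itemize}
\item[(i)] For $T\in\cl A$, we have $d(T)=\max_\varphi N_\varphi(T)$. Moreover, $d(ETE)\geq N_\varphi(T)$ for every $E\in\cl E_\varphi$.
\item[(ii)] Either $\cl E_\varphi$ decreases strongly to zero, or it has a least element $E$. In the second case, $EL\in\{0,E\}$ for every $L\in\cl L$.
\end{itemize}
\end{lemma}

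\begin{proof}
(i) Let $E_{\cl F,\varphi}$ be the atom of $\cl F$ on which $\varphi$ equals one. Every test interval dominates some $E_{\cl F,\varphi}$, and these atoms are test intervals. Hence $N_\varphi(T)\leq d(T)$. The sets
$$\{\varphi:\|E_{\cl F,\varphi}TE_{\cl F,\varphi}\|\geq d(T)\}$$
are non-empty and closed, and they decrease with $\cl F$. A character in their intersection has $N_\varphi(T)=d(T)$. The second claim follows from the first, because $N_\varphi(ETE)=N_\varphi(T)$.

(ii) Let $L_0$ be the meet of all $L\in\cl L$ with $\varphi(L)=1$, and let $M_0$ be the join of all $M\in\cl L$ with $\varphi(M)=0$. The test intervals decrease strongly to $E=L_0M_0^\perp$. If $E\neq0$, then $L_0\not\leq M_0$, which forces $\varphi(L_0)=1$ and $\varphi(M_0)=0$. Thus $E\in\cl E_\varphi$. Every $L\in\cl L$ satisfies $L\geq L_0$ or $L\leq M_0$, which gives the last claim.
\end{proof}

\begin{theorem}\label{th_main}
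Let $\cl L$ be a CSL and $\cl A=\Alg\cl L$. For every $T\in\cl A$,
$$d(T)=\dist(T,\Rad\cl A)=\max\{r(AT):A\in\Ball(\cl A)\}.$$
In particular, $\Rad\cl A=\{T\in\cl A:d(T)=0\}$.
\end{theorem}

\begin{proof}
By Lemma \ref{l_easy} (i), it suffices to assume that $d(T)=1$ and to find $A\in\Ball(\cl A)$ with $r(AT)\geq1$. Choose $\varphi$ with $N_\varphi(T)=1$. For every interval $E$ and every $A\in\cl A$,
\begin{equation}\label{eq_comp}
E(AT)^jE=(EAE\cdot ETE)^j,\qquad j\in\bb N .
\end{equation}
If $\cl E_\varphi$ has a least element $E$, then $\|ETE\|=1$. By Lemma \ref{l_local} (ii), $A=(ETE)^*$ belongs to $\cl L'\subseteq\cl A$, and $r(AT)\geq1$ by (\ref{eq_comp}). We may thus assume that $\cl E_\varphi$ decreases strongly to zero.

We first establish the following statement.
\begin{itemize}
\item[($*$)] For every $\eps>0$ and $E\in\cl E_\varphi$, there are a test interval $E'\leq E$, an operator $A=E'AE'\in\Ball(\cl A)$ and a unit vector $v\in E'H$ such that $\|E'TE'\|<1+\eps$ and $\|ATv-v\|<\eps$.
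\end{itemize}
Let $\kappa$ correspond to $\eta=\eps/2$ in Theorem \ref{th_fixed}. Choose a test interval $E'\leq E$ for which $\lambda=\|E'TE'\|$ satisfies $\lambda<1+\eps/2$ and $\lambda^{-2}>1-\kappa$. By Lemma \ref{l_local} (i), the contraction $T'=\lambda^{-1}E'TE'$ has $d(T')\geq\lambda^{-1}$. Theorem \ref{th_fixed}, applied to $\cl L_{E'}$, gives $A$ and $v$ with $\|AT'v-v\|<\eps/2$. Since $ATv=\lambda AT'v$ and $\lambda\geq1$, this proves ($*$).

Using ($*$), choose inductively test intervals $E_1\geq E_2\geq\cdots$, contractions $A_k=E_kA_kE_k$ in $\cl A$ and unit vectors $v_k\in E_kH$ such that
$$\|A_kTv_k-v_k\|<\frac1k,\qquad\|E_{k+1}v_k\|<\frac1k,\qquad\|E_{k+1}Tv_k\|<\frac1k .$$
The last two conditions can be met because $\cl E_\varphi$ decreases to zero. The projections $Q_k=E_k-E_{k+1}$ are mutually orthogonal and belong to $\cl A$. Hence the strongly convergent sum
$$A=\sum_{k=1}^\infty Q_kA_kQ_k$$
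lies in $\Ball(\cl A)$. Put $X_k=E_kATE_k$. Since $E_kA=Q_kA_kQ_k+AE_{k+1}$, we have
$$X_kv_k-v_k=Q_k(A_kTv_k-v_k)-E_{k+1}v_k-Q_kA_kE_{k+1}Tv_k+AE_{k+1}Tv_k ,$$
and so $\|X_kv_k-v_k\|<4/k$. As $\|X_k\|\leq\|T\|$, it follows that $\|X_k^jv_k-v_k\|\to0$ as $k\to\infty$, for each fixed $j$. By (\ref{eq_comp}), $\|(AT)^j\|\geq1$ for every $j$. Thus $r(AT)\geq1$.
\end{proof}

Condition (iii) below is the formulation of the conjecture in terms of test intervals.

\begin{corollary}\label{c_equiv}
For $T\in\cl A$, we have $\lim_km_k(T)^{1/k}=d(T)$, and the following are equivalent:
\begin{itemize}
\item[(i)] $T\in\Rad\cl A$;
\item[(ii)] $T$ is in the norm closed linear span of $\{LAL^\perp:L\in\cl L,\ A\in\cl A\}$;
\item[(iii)] $N_\varphi(T)=0$ for every character $\varphi$ of $C^*(\cl L)$;
\item[(iv)] $m_k(T)^{1/k}\to0$.
\end{itemize}
\end{corollary}

\begin{proof}
Since $m_k(T)\geq r(AT)^k$ for $A\in\Ball(\cl A)$, the first claim follows from Theorem \ref{th_main} and Lemma \ref{l_easy} (ii). With Lemma \ref{l_local} (i), this shows that each of (i), (iii) and (iv) is equivalent to $d(T)=0$. The continuous seminorm $d$ vanishes on every $LAL^\perp$, so (ii) implies $d(T)=0$. Conversely, $T-\Delta_{\cl F}(T)$ is the sum of the operators $E_qTE_p$ with $q<p$. Each of these equals $L(E_qTE_p)L^\perp$, where $L=\sum_{q'\leq q}E_{q'}$. Hence $d(T)=0$ implies (ii).
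\end{proof}

\subsection{Algebras containing a masa}\label{ss_masa}

Let $\cl B$ be a weak* closed algebra of operators on $H$ that contains a masa $\cl D$. Then $\cl L=\Lat\cl B$ is a CSL contained in $\cl D$. The inclusion of $\cl B$ in $\Alg\cl L$ can be strict \cite{arveson}. Nevertheless, Lemma \ref{l_move} (ii) has an analogue in $\cl B$. The proof uses compressions of invariant projections of an ampliation, a device from \cite{arveson} and \cite{st}.

\begin{lemma}\label{l_masa}
If $x$ and $y$ are unit vectors with $x\succeq_\eps y$, then there is $A\in\Ball(\cl B)$ with $\|Ax-y\|\leq2\sqrt\eps$.
\end{lemma}

\begin{proof}
Let $a$ exceed the norm of the functional $A\mapsto\ip{Ax}{y}$ on $\cl B$. The predual of $\cl B$ is a quotient of the trace class. Hence there are $\xi,\eta\in H\otimes\ell^2$ with $\|\xi\|^2,\|\eta\|^2\leq a$ such that $\ip{Ax}{y}=\ip{(A\otimes I)\xi}{\eta}$ for $A\in\cl B$. Put $\pi(A)=A\oplus(A\otimes I)$, and let $Q$ be the projection onto the orthogonal complement of $\pi(\cl B)(x\oplus\xi)$. Then
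$$Q(x\oplus\xi)=0\qquad\mbox{and}\qquad Q^\perp(y\oplus(-\eta))=0 .$$
Let $h$ be the compression of $Q$ to the first summand. Since the kernel of $Q$ is invariant under $\pi(\cl B)$, we have $\pi(A)^*Q\pi(A)\leq\|A\|^2Q$, and hence
$$A^*hA\leq\|A\|^2h,\qquad A\in\cl B .$$
Also, $Q$ commutes with $\pi(\cl D)$, so $h\in\cl D$. Let $0\leq s<t$ and $A\in\cl B$. Applying the last inequality to $A'=\chi_{[t,1]}(h)A\chi_{[0,s]}(h)$ gives $t\|A'\|^2\leq s\|A'\|^2$, so $A'=0$. Thus $\chi_{[0,s]}(h)\in\cl L$ for all $s\geq0$. Integrating over $s$, we get $\ip{hy}{y}\leq\ip{hx}{x}+\eps$.

Now $Q(x\oplus(-\xi))=2Q(x\oplus0)$ and $Q^\perp(y\oplus\eta)=2Q^\perp(y\oplus0)$. Therefore
$$4\ip{hx}{x}\leq1+a\qquad\mbox{and}\qquad4\big(1-\ip{hy}{y}\big)\leq1+a .$$
Adding these inequalities gives $a\geq1-2\eps$. By weak* compactness, some $A\in\Ball(\cl B)$ has $\re\ip{Ax}{y}\geq1-2\eps$, and then $\|Ax-y\|^2\leq4\eps$.
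\end{proof}

\begin{theorem}\label{th_masa}
Let $\cl B$ be a weak* closed algebra containing a masa, and let $d$ be defined by the lattice $\cl L=\Lat\cl B$. For every $T\in\cl B$,
$$d(T)=\dist(T,\Rad\cl B)=\sup\{r(AT):A\in\Ball(\cl B)\}.$$
In particular, $\Rad\cl B=\cl B\cap\Rad(\Alg\cl L)$.
\end{theorem}

\begin{proof}
By Lemma \ref{l_easy} (i), we may assume that $d(T)=N_\varphi(T)=1$ for some $\varphi$, and it suffices to show that the supremum is at least one.

Suppose that $\cl E_\varphi$ has a least element $E$. Then $x\succeq_0y$ for any two unit vectors $x,y\in EH$. Let $v\in EH$ be a unit vector with $ETv\neq0$. By Lemma \ref{l_masa}, there is $A=EAE\in\Ball(\cl B)$ with $ATv=\|ETv\|v$. Hence the supremum is at least $\|ETE\|=1$.

Otherwise, let $E'$, $A$ and $v$ be as in ($*$), with $\eps<1/2$, and put $z=E'Tv$. Then $|\,\|z\|-1|<\eps$, and
$$\|L^\perp v\|\leq\|L^\perp Az\|+\eps\leq\|L^\perp z\|+\eps,\qquad L\in\cl L .$$
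It follows that $z/\|z\|\succeq_{4\eps}v$. By Lemma \ref{l_masa}, there is $A'=E'A'E'\in\Ball(\cl B)$ with $\|A'Tv-v\|\leq\eps+4\sqrt\eps$. Since $\eps$ is arbitrary, ($*$) holds with the contraction taken from $\cl B$. The operator $\sum_kQ_kA_kQ_k$ in the proof of Theorem \ref{th_main} then belongs to $\cl B$, and that proof applies unchanged.
\end{proof}

\begin{remark}
\rm
For $T\in\cl A$, the number $d(T)$ is the infimum of $\|b^{1/2}Tb^{-1/2}\|$ over all potentials $b$. Indeed, conjugation by a potential built on $\cl F$ leaves $\Delta_{\cl F}(T)$ unchanged, and the other blocks can be made as small as we wish. In the language of \cite{pd}, Theorem \ref{th_main} thus says that the structured singular value of $T$ relative to $\cl A$ equals its upper bound given by scalings. For operators outside $\cl A$, this equality can fail even when $\cl A$ is an algebra of diagonal matrices (see \cite{pd}). Membership of $T$ in $\cl A$ is therefore essential in Section \ref{s_pure}.
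\end{remark}

By Corollary \ref{c_equiv}, the radical is the intersection of the ideals $\cl A_\varphi=\{T\in\cl A:N_\varphi(T)=0\}$. If $\cl E_\varphi$ has a countable cofinal subset, the intervals $E_k$ in the proof of Theorem \ref{th_main} can be chosen cofinal, and the same proof shows that $\cl A/\cl A_\varphi$ is semisimple. We do not know whether this quotient is semisimple for every character $\varphi$.

\end{document}
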